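\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\Q}{\mathbf Q}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Nonlinear $p$-evolution equations]{On the Cauchy problem for nonlinear $p$-evolution equations: necessary and sufficient conditions for well-posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

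\begin{document}

\begin{abstract}
We study fully nonlinear evolution systems of arbitrary order $p$ in one space variable, with real, simple and nonzero characteristics. On the line, we prove that the Cauchy problem is locally well-posed in Sobolev spaces of high order if and only if the dispersion relation at small constant states $c$ satisfies $\Re\mu(c,\xi)\le C(1+|c|^2|\xi|^{p-1})$. Otherwise, generic data have no solution. On the circle, the problem is well-posed in both time directions if and only if each linearized operator has its spectrum in a vertical strip. Otherwise, existence fails even for Gevrey data.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the nonlinear Cauchy problem
\begin{equation}\label{cp}
\begin{cases}
\partial_t u=F(u,\partial_xu,\dots,\partial_x^pu), & (t,x)\in[0,T]\times\X,\\
u(0,x)=\phi(x), & x\in\X,
\end{cases}
\end{equation}
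where $\X$ is $\R$ or $\T=\R/2\pi\Z$, $p\ge2$, the unknown takes values in $\R^N$, and $F=F(z_0,\dots,z_p)$ is smooth with $F(0)=0$. We write $Ju=(u,\partial_xu,\dots,\partial_x^pu)$ and $A_k=\partial F/\partial z_k$. The linearized operator and its symbol are
$$
L[u]=\sum_{k=0}^pA_k(Ju)\partial_x^k,\qquad A(z,\xi)=\sum_{k=0}^pA_k(z)(i\xi)^k.
$$
Let $\Omega$ be a convex open set of values of $z$, containing $0$ if $\X=\R$. Our only structural assumption is that $\partial_t-L[u]$ is a $p$-evolution operator with real, simple and nonzero characteristics:
\begin{itemize}
\item[(H)] \emph{for $z\in\Omega$, the eigenvalues of $i^pA_p(z)$ are $ia_1(z),\dots,ia_N(z)$, where the $a_j(z)$ are real, distinct and nonzero.}
\end{itemize}
This covers every real scalar equation of odd order with $\partial F/\partial z_p\ne0$, hence the equations of KdV type. With $N=2$ it covers Schr\"odinger-type equations of every even order, with nonlinearities depending on $u$, $\bar u$ and their derivatives.

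For linear equations with constant coefficients, well-posedness is decided by Petrowsky's condition: the eigenvalues $\mu$ of the symbol must satisfy $\Re\mu\le C$, see \cite{Miz}. With variable coefficients, what matters is the size of the lower order terms along bicharacteristics. We refer to \cite{Miz,Tar,Kim} for characterizations of $L^2$ well-posedness when $p\le6$, and to \cite{ABZ1,ABZ2} for the $H^\infty$ theory. For arbitrary $p$, Arias Junior, Ascanelli and Cappiello \cite{AAC} considered operators whose coefficient of $D_x^{p-j}$ has imaginary part bounded below by a multiple of $\langle x\rangle^{-\sigma_{p-j}}$ on a half-line. They showed that well-posedness in the Gevrey class of order $\theta>1$ forces
\begin{equation}\label{Xi}
\Xi:=\max_{1\le j\le p-1}\{(p-1)(1-\sigma_{p-j})-j+1\}\le1/\theta .
\end{equation}
Sufficient conditions were then found in \cite{AACM}. A main motivation for this theory is the nonlinear problem, cf.\ \cite{AACkdv,AACM}. There the decay of the coefficients cannot be prescribed. They are functions of the solution, which is merely square integrable on $\R$ and does not decay at all on $\T$.

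We fix an integer $r=r(p)\geq 2p+1$, specified in Section \ref{sec:prel}, and set
$$
s_0=r+2p,\qquad \mathcal U=\{\phi\in H^r(\X;\R^N): J\phi(x)\in\Omega\ \text{for all }x\}.
$$
The set $\mathcal U$ is open in $H^r$, and we give it the topology of $H^r$.

\begin{definition}
The problem \eqref{cp} is well-posed on an open set $\mathcal O\subset\mathcal U$ if, for all real $s>s_0$ and all $\phi\in\mathcal O\cap H^s$, there are $T>0$ and a neighborhood of $\phi$ in $H^s$ with the following property. Each datum in the neighborhood has a unique solution in $C([0,T];H^s)$; this solution depends continuously on the datum, and lies in $C([0,T];H^\infty)$ if the datum is in $H^\infty$.
\end{definition}

By an \emph{$H^s$ solution} we mean any solution in $L^\infty([0,T];H^s)$, for some $T>0$. A property is \emph{generic} if it holds outside a meagre set. The known results are best described with the help of the model equation
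\begin{equation}\label{model}
\partial_tu+\partial_x^pu=u\,\partial_x^ku,\qquad p\ \text{odd},\quad 1\le k\le p-1.
\end{equation}
\begin{itemize}
\item On $\R$, Kenig, Ponce and Vega \cite{KPV} solved all semilinear polynomial equations of odd order in \emph{weighted} Sobolev spaces. Without weights, Harrop-Griffiths \cite{HG} treated the case $p=3$ when the term $u\partial_x^2u$ is absent. Kenig and Pilod \cite{KP} treated the KdV hierarchy and related equations, and noted that their method does not seem to reach the whole class of \cite{KPV}. Pilod \cite{Pil} showed that terms like $u\partial_x^2u$ prevent the flow from being $C^2$, which leaves well-posedness undecided. Sufficient conditions for fully nonlinear equations of third order are in \cite{CKS,AAW}. A necessary and sufficient condition was recently found by Kondo and Okamoto \cite{KO2} for semilinear equations with $p=2$, following an example of Christ \cite{Chr}.
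\item On $\T$, Tsugawa \cite{Tsu} classified the semilinear polynomial equations of odd order $p\ge5$ whose nonlinearity involves at most three derivatives. They are either well-posed in both time directions or of parabolic nature. For $p=3$ see \cite{Roy}. For semilinear equations with $p=2$ see \cite{Chi} and the characterization in \cite{KO1}.
\end{itemize}
Two questions are therefore open for general $p$, even for semilinear scalar equations.
\begin{itemize}
\item[\bf Q1)] For which $F$ is \eqref{cp} well-posed in the unweighted spaces $H^s(\R)$?
\item[\bf Q2)] For which $F$ is it well-posed on $\T$, and does Gevrey regularity of the data help in the remaining cases?
\end{itemize}

We answer both for the whole class defined by (H). For a constant state $c\in\R^N$ we abbreviate $z=(c,0,\dots,0)$ to $c$.

\begin{theorem}\label{thm1}
Let $\X=\R$ and assume {\rm(H)}. The problem \eqref{cp} is well-posed on $\mathcal U$ if and only if there is $C>0$ such that every eigenvalue $\mu$ of $A(c,\xi)$ satisfies
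\begin{equation}\label{P}
\Re\mu\le C\big(1+|c|^2|\xi|^{p-1}\big)\qquad\text{for all $\xi\in\R$ and all small $c\in\R^N$.}
\end{equation}
If \eqref{P} fails, then:
\begin{itemize}
\item[(i)] for every $\ell\ge0$ and every sufficiently large $s$, a generic datum in $H^{s+\ell}$ has no $H^s$ solution;
\item[(ii)] if $N=1$, or if \eqref{P} already fails for $c=0$, a generic datum in $H^\infty$ has no $H^{2p+1}$ solution.
\end{itemize}
\end{theorem}

\begin{remark}
Condition \eqref{P} is a nonlinear form of Petrowsky's condition. It involves only the linear and quadratic terms of $F$ at the origin, see \eqref{P'}, and yet it decides well-posedness for large data. For semilinear Schr\"odinger equations it reduces to the condition of \cite{KO2}. It also takes dissipation into account. For instance, $\partial_tu+\partial_x^3u=(\eps+u)\partial_x^2u$ is well-posed for every $\eps>0$, however negative $\eps+\phi$ may be.
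\end{remark}

On the circle we also use the Gevrey spaces $H^0_{\rho;\theta}=\{\phi:e^{\rho\langle D\rangle^{1/\theta}}\phi\in L^2\}$, where $D=-i\partial_x$. We regard $L[\phi]$ as an operator in $L^2(\T;\C^N)$ with domain $H^p$.

\begin{theorem}\label{thm2}
Let $\X=\T$ and assume {\rm(H)}. Let $Y$ be any of the spaces $H^s$ with $s>s_0$, $H^\infty$, or $H^0_{\rho;\theta}$ with $\rho>0$ and $\theta>1$. There are disjoint open sets $\mathcal G_-,\mathcal G_+\subset\mathcal U$, independent of $Y$ and with dense union, such that:
\begin{itemize}
\item[(i)] a smooth $\phi\in\mathcal G_-\cup\mathcal G_+$ lies in $\mathcal G_-$ if and only if the real part of the spectrum of $L[\phi]$ is bounded above;
\item[(ii)] the problem \eqref{cp} is well-posed on $\mathcal G_-$;
\item[(iii)] a generic datum in $Y\cap\mathcal G_+$ has no $H^{s_0}$ solution.
\end{itemize}
Moreover, for every open set $\mathcal O\subset\mathcal U$ the following are equivalent:
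\begin{itemize}
\item[(a)] the problem \eqref{cp} is well-posed on $\mathcal O$ both forward and backward in time;
\item[(b)] every datum in $Y\cap\mathcal O$ has an $H^{s_0}$ solution on some interval $[-T,T]$;
\item[(c)] for every smooth $\phi\in\mathcal O$, the spectrum of $L[\phi]$ lies in a vertical strip.
\end{itemize}
If $N=1$, they are also equivalent to:
\begin{itemize}
\item[(d)] for every smooth $\phi\in\mathcal O$,
$$
\int_\T\frac{A_{p-1}(J\phi)}{A_p(J\phi)}\,dx=0,\qquad \int_\T\res L[\phi]^{l/p}\,dx=0\quad (l=2,4,\dots,p-3).
$$
\end{itemize}
Here $L^{1/p}$ is the real $p$-th root of $L$ as a formal series in decreasing powers of $\partial_x$, and $\res$ is the coefficient of $\partial_x^{-1}$.
\end{theorem}

\begin{remark}
For $p=5$, $A_5=1$, $A_4=0$, condition {\rm(d)} is Tsugawa's condition $\int A_2\,dx=0$. For $p=7$, $A_7=1$, $A_6=0$, it reads $\int A_4\,dx=\int(7A_2-3A_4A_5)\,dx=0$. The integrands in {\rm(d)} are known in the classification of integrable equations as the even canonical densities \cite{MSS}.
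\end{remark}

For real scalar equations $\partial_tu+\partial_x^pu=G(u,\dots,\partial_x^{p-1}u)$, with $p$ odd and $G=O(|z|^2)$, the answers become the following.
\begin{itemize}
\item[\bf A1)] The problem on $\R$ is well-posed exactly when the Taylor expansion of $G$ contains no monomial $u\partial_x^ku$ with $k$ even and $k>(p-1)/2$. This is the condition $\Xi\le0$ for these terms, with the exponents $\sigma_{p-j}=1/2$ that correspond to $L^2$. Thus \eqref{model} with $k=2$ is well-posed for $p\ge5$, while for $p=3$ a generic $H^\infty$ datum has no $H^7$ solution.
\item[\bf A2)] The problem on $\T$ is well-posed in both directions exactly when the $(p-1)/2$ identities (d) hold. No Gevrey class of order $\theta>1$ restores solvability when they fail, as they do for \eqref{model} whenever $k$ is even.
\end{itemize}

\begin{remark}
We have not tried to lower $s_0$, and the results quoted above require less regularity where they apply. Multiple characteristics, which occur for complex-valued equations of odd order, are not covered. For $N\ge2$, Theorem \ref{thm1}{\rm(i)} excludes any fixed loss of derivatives, but we do not know whether the conclusion of {\rm(ii)} always holds. On $\T$, the forward problem alone is left undecided on the nowhere dense set $\mathcal U\setminus(\mathcal G_-\cup\mathcal G_+)$.
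\end{remark}

Section \ref{sec:prel} collects the nonlinear estimates and the symbolic calculus that we need, and Section \ref{sec:idea} describes the strategy. In Section \ref{sec:red} we reduce the linearized operator to normal form. Section \ref{sec:above} constructs the solutions, Section \ref{sec:below} proves the instability estimates, and Section \ref{sec:proofs} completes the proofs of the two theorems.

\section{Preliminaries}\label{sec:prel}

We write $\|\cdot\|_s$ for the norm of $H^s$, $\|\cdot\|=\|\cdot\|_0$, and $\langle\cdot,\cdot\rangle$ for the product of $L^2$. We use Moser's inequalities \cite[Chapter 13]{Tay}: for $s\ge0$ and smooth $G$ with $G(0)=0$,
\begin{gather}
\|G(v)\|_s\le C(\|v\|_{L^\infty})\|v\|_s,\qquad \|vw\|_s\le C(\|v\|_{L^\infty}\|w\|_s+\|v\|_s\|w\|_{L^\infty}),\label{moser}\\
\|\partial_x^{\beta_1}v\cdots\partial_x^{\beta_\nu}v\|\le C\|v\|_{L^\infty}^{\nu-1}\|v\|_{\beta_1+\dots+\beta_\nu}.\label{moser2}
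\end{gather}
Set
$$
\mathcal R(u,w)=F(Ju+Jw)-F(Ju)-L[u]w,\qquad
L_n[u]=\sum_{0\le l\le k\le p}\binom nl\,\partial_x^l\big(A_k(Ju)\big)\,\partial_x^{k-l},
$$
so that $L_0=L$.

\begin{lemma}\label{lem:nl}
The following estimates hold uniformly on the indicated bounded sets.
\begin{itemize}
\item[(i)] If $u,w$ are bounded in $H^{2p+1}$, and $\Theta$ is a bounded real function with $|\Theta'|\le1$, then $\|e^\Theta\mathcal R(u,w)\|\le C\|e^\Theta w\|$, with $C$ independent of $\Theta$.
\item[(ii)] If $u,w$ are bounded in $H^s$, $s\ge p+1$, then $\|\mathcal R(u,w)\|_{s-p}\le C\|w\|_{p+1}$.
\item[(iii)] If $u\in H^\infty$ is bounded in $H^{2p+1}$ and $n>2p$, then $\|\partial_x^nF(Ju)-L_n[u]\partial_x^nu\|\le C_n\|u\|_n$.
\end{itemize}
\end{lemma}

\begin{proof}
By Taylor's formula, $\mathcal R$ is a quadratic form in $Jw$ whose coefficients are smooth functions of $(Ju,Jw)$. So (ii) follows from \eqref{moser}. On each unit interval $I$, interpolation gives
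$$
\|\mathcal R\|_{L^2(I)}\le C\|w\|_{H^p(I)}\|w\|_{H^{p+1}(I)}\le C\|w\|_{L^2(I)}\|w\|_{H^{2p+1}(I)}.
$$
Since $\Theta$ varies by at most $1$ on $I$, we obtain (i) by summing the squares.

The function $\partial_x^nF(Ju)$ is a sum of monomials $G(Ju)\prod_i\partial_x^{\alpha_i+k_i}u$ with $\alpha_i\geq1$, $\sum\alpha_i=n$ and $k_i\le p$. As $n>2p$, at most one factor has order $\ge n$. By Fa\`a di Bruno's formula, the monomials having such a factor add up to $L_n[u]\partial_x^nu$. Any other monomial is clearly $O(\|u\|_n)$ in $L^2$ if at most one of its factors has order $>2p$. If there are $\nu\ge2$ such factors, they are derivatives of $\partial_x^{2p}u$ of total order at most $n-\nu p\le n-2p$, and \eqref{moser2} applies.
\end{proof}

By (H) and analytic perturbation theory, for large $|\xi|$ the matrix $A(z,\xi)$ has simple eigenvalues $\mu_j(z,\xi)=ia_j(z)\xi^p+\cdots$. They are Laurent series in $\xi$ with coefficients in $C^\infty(\Omega)$, convergent for large $|\xi|$ locally uniformly in $z$. Since $\Omega$ is convex, there is a matrix series $E(z,\xi)=E_0(z)+O(\xi^{-1})$ of the same kind, with $E_0$ invertible, such that $E^{-1}AE=\diag(\mu_j)$.

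A \emph{coefficient} is a map $u\mapsto f[u]\in C^\infty(\X;\C)$, defined for the $u\in H^\infty$ whose jets $Ju$ lie in $\Omega$. We write $f\in\mathcal B$ if for every $k$ there is $k'$ with the following property: $f$ is bounded and Lipschitz from the $H^{k'}$ norm to the $W^{k,\infty}$ norm, on every bounded set of $H^{k'}$ whose jets lie in a compact subset of $\Omega$. Replacing $W^{k,\infty}$ by $H^k$ or by $W^{k,1}$, we obtain the classes $\mathcal H$ and $\mathcal L$. The class $\mathcal B$ is an algebra, stable under $\partial_x$ and $\exp$, and it contains $G(Ju)$ for all $G\in C^\infty(\Omega)$. The classes $\mathcal L\subset\mathcal H$ are ideals of $\mathcal B$, and $\mathcal H\cdot\mathcal H\subset\mathcal L$.

A \emph{symbol} of order $d$ is a formal series $X=\sum_{k\le d}X_k\xi^k$, where the $X_k$ are matrices with entries in $\mathcal B$. We identify differential operators with their symbols, and set
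$$
X\#X'=\sum_{\alpha\ge0}\frac1{\alpha!}\partial_\xi^\alpha X\,D_x^\alpha X',\qquad X^*=\sum_{\alpha\ge0}\frac1{\alpha!}\partial_\xi^\alpha D_x^\alpha\,{}^t\overline X .
$$
A \emph{gauge} is a symbol $Q$ of order $0$ such that $Q_0^{-1}$ has entries in $\mathcal B$. It has an inverse $Q^{-1}$ for $\#$. We write $X\sim\Lambda$ if $Q\#X\#Q^{-1}-\Lambda$ has order $0$ for some gauge $Q$.

We quantize by $\op(X)=\sum_{k\ge-p}X_kD^k\chi(D)$. On $\R$, the function $\chi\ge0$ is smooth, equal to $0$ for $\xi\le1$ and to $1$ for $\xi\ge2$, and we put $\Q=\op(Q)$. On $\T$, $\chi$ is the indicator function of $\xi\neq0$, and we put
$$
\Q=Q_0+\sum_{-p\le k<0}Q_kD^k\mathbf 1_{|D|\ge\xi_0}.
$$
This operator differs from $\op(Q)$ by a smoothing operator. We take $\xi_0$ so large that it is invertible on $L^2(\T)$ and on $H^p(\T)$.

Let $X$ be a differential operator of order $p$, and let $X\sim\Lambda$ through the gauge $Q$. The composition and Sobolev continuity theorems for the classes $S^d_{1,0}$, see \cite{Kum}, give
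\begin{gather}
\|\Q Xv-\op(\Lambda)\Q v\|\le C\|v\|,\label{conj}\\
\|v\|_s\le C(\|\Q v\|_s+\|v\|_{-p})\qquad\text{for real $v$ and $s=0,p$.}\label{ell}
\end{gather}
On $\R$, \eqref{ell} uses that $|\hat v|$ is even. On $\T$, if $\Lambda$ is differential, it may replace $\op(\Lambda)$ in \eqref{conj}.

Each bound of this kind used below involves finitely many derivatives of the coefficients. We choose $r$ so large that all of them are uniform on small balls of $\mathcal U$, and that $\Q$ is Lipschitz there, from $H^r$ to the bounded operators on $L^2$. They then extend by continuity to nonsmooth $u$. The integer $n$ enters our constructions only through numerical factors and powers of positive functions. So it affects the constants, but neither $r$ nor the balls.

\section{Idea of the proof}\label{sec:idea}

Condition \eqref{P} has a simple interpretation. A wave of frequency $\lambda$ covers a distance of order $\lambda^{p-1}t$ in time $t$. A background equal to $c$ along its path has squared $L^2$ norm of order $|c|^2\lambda^{p-1}t$, and it amplifies the wave by $e^{t\Re\mu(c,\lambda)}$. Thus \eqref{P} says that the amplification is controlled by the time and by the $L^2$ norm of the background.

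Only constant backgrounds matter, for an algebraic reason. Integrable coefficients and derivatives of square integrable ones form an ideal, modulo which $\#$ is the pointwise product. Any lower order term in this ideal can be removed by a gauge, and any such term can also be created. We use the second possibility to complete a square. On the circle, gauges remove everything except certain mean values, which can be read off the spectrum. In both cases the aim is the following property.

\begin{definition}\label{def:stable}
A datum $\phi\in\mathcal U$ is stable if it is the center of a ball $\mathcal V\subset\mathcal U$ such that, for every $n\ge0$, we have $L_n\sim\Lambda$ for some symbol $\Lambda$ with
$$
\Re\langle\op(\Lambda[u])w,w\rangle\le C_n\|w\|^2,\qquad u\in\mathcal V\cap H^\infty,\quad w\in H^\infty.
$$
\end{definition}

Gauges have long been used for such problems, see \cite{HO,KPV,Tar,ABZ1}. Our reduction on the circle is in the spirit of \cite{BBM}.

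Nonexistence is obtained from quantitative instability by a category argument, as in \cite{KO2}. For $s\ge p+1$ and $K\in\N$, let $\mathcal S_K(s)$ be the set of data having a solution on $[0,1/K]$ with $\|u(t)\|_s\le K$.

\begin{lemma}\label{lem:baire}
Let $Y\subset H^s$ be a Sobolev space, $H^\infty$ or $H^0_{\rho;\theta}$, and let $\mathcal O\subset Y$ be open. If none of the sets $\mathcal S_K(s)\cap Y$ has an interior point in $\mathcal O$, then a generic datum in $\mathcal O$ has no $H^s$ solution. On $\R$, this applies with $\mathcal O=Y$ as soon as no $\mathcal S_K(s)$ contains a neighborhood of $0$ in $Y$.
\end{lemma}

\begin{proof}
Solutions bounded in $H^s$ have time derivatives bounded in $H^{s-p}$. By Ascoli's theorem, a subsequence of their jets converges locally uniformly. Hence $\mathcal S_K(s)$ is closed under locally uniform limits, and Baire's theorem gives the first claim. On $\R$, suppose that $\phi_0$ is an interior point. Then $\phi_0(\cdot+n)+\phi\in\mathcal S_K(s)$ for all $n$ and all $\phi$ in a fixed neighborhood of $0$, by translation invariance. Letting $n\to\infty$ we get $\phi\in\mathcal S_K(s)$.
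\end{proof}

\section{Reduction of the linearized operator}\label{sec:red}

Put $a=\diag(a_j(Ju))$. Both reductions iterate the next step.

\begin{lemma}\label{lem:step}
Let $1\le k\le p-1$ and $l=p-1-k$. Let $X=ia\xi^p+\cdots$ be a symbol whose coefficients of order $>k$ are diagonal. The following conjugations $X\mapsto Q\#X\#Q^{-1}$ leave those coefficients unchanged.
\begin{itemize}
\item[(a)] $Q=I+S\xi^{k-p}$ adds $i[S,a]$ to $X_k$. In particular, a suitable off-diagonal $S$, with entries $i(X_k)_{jj'}/(a_{j'}-a_j)$, replaces $X_k$ by its diagonal part.
\item[(b)] Let $X_k$ and $S$ be diagonal. Then $Q=I+S\xi^{-l}$ if $l\ge1$, or $Q=e^S$ if $l=0$, adds $-pa|a|^{-l/p}\partial_x(|a|^{l/p}S)$ to $X_k$.
\end{itemize}
\end{lemma}

\begin{proof}
The change in $X$ is $(Q\#X-X\#Q)\#Q^{-1}$. In case (a) its leading term is the matrix commutator $i[S,a]\xi^k$. In case (b) the off-diagonal part of $X$ contributes only to orders $<k$. The leading term is then
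$$
\partial_\xi(S\xi^{-l})D_x(ia\xi^p)-\partial_\xi(ia\xi^p)D_x(S\xi^{-l})=-(lS\partial_xa+pa\partial_xS)\xi^k.\qedhere
$$
\end{proof}

\subsection{Reduction on the line}
Let $g_j^0(\xi)$ and $g_j^1(\xi)$ be the polynomial parts of $\Re\mu_j(0,\xi)$ and of $\nabla_c\Re\mu_j(0,\xi)$. Their degrees $m_j$ and $k_j$ are at most $p-1$; we give the zero polynomial degree $0$. For small $c$ and large $\xi>0$,
\begin{equation}\label{taylor}
\Re\mu_j(c,\xi)=g_j^0(\xi)+g_j^1(\xi)\cdot c+O(1+|c|^2\xi^{p-1}).
\end{equation}
We shall see in Section \ref{sec:proofs} that \eqref{P} is equivalent to the following condition:
\begin{equation}\label{P'}
\text{for every $j$, }\ g_j^0\ \text{is bounded above on }[0,\infty)\ \text{ and }\ 2k_j\le m_j+p-1.
\end{equation}

\begin{proposition}\label{prop:line}
If $\X=\R$ and \eqref{P'} holds, every $\phi\in\mathcal U$ is stable.
\end{proposition}

\begin{proof}
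\emph{The ideal.} Set
$$
\mathcal N=\partial_x\mathcal H+\mathcal L\subset\mathcal H,\qquad \mathcal M=\{f\in\mathcal B:\partial_xf\in\mathcal N\}\supset\C+\mathcal H.
$$
If $f\in\mathcal B$ and $\partial_xf\in\mathcal H$, the identity $f\partial_xh=\partial_x(fh)-h\partial_xf$ shows that $f\mathcal N\subset\mathcal N$. Hence $\mathcal M$ is an algebra, stable under $\exp$, and $\mathcal N$ is an ideal of $\mathcal M$. The map $\partial_x:\mathcal M\to\mathcal N$ is onto, because $\int_{-\infty}^x$ maps $\mathcal L$ into $\mathcal B$. We write $\equiv$ for congruence modulo $\mathcal N$. For $G\in C^\infty(\Omega)$, Taylor's formula gives
\begin{equation}\label{cong}
G(Ju)\in\mathcal M,\qquad G(Ju)\equiv G(0)+\partial_{z_0}G(0)\,u .
\end{equation}
For symbols with coefficients in $\mathcal M$ we have $X\#X'\equiv XX'$ and $X^*\equiv{}^t\overline X$, since all other terms contain an $x$-derivative.

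\emph{The symbol $\Lambda$.} By \eqref{P'} there is $\delta>0$ such that each $g_j^0+\delta\xi^{m_j}$ is bounded above on $[0,\infty)$. Put
$$
H_j=\Im\mu_j(Ju,\xi),\qquad \Gamma_j=1-\frac1{2\delta}\,\xi^{-m_j}g_j^1(\xi)\cdot u,
$$
and define $\Lambda=\diag(\Lambda_j)$ by
$$
\Lambda_j=\frac i2(H_j+H_j^*)+(g_j^0+\delta\xi^{m_j})-\delta\,\Gamma_j^*\#\xi^{m_j}\#\Gamma_j .
$$
Up to bounded operators, the three terms quantize to a skew-symmetric operator, a multiplier bounded above, and $-\delta\op(\Gamma_j)^*\op(\xi^{m_j})\op(\Gamma_j)\le0$. So $\Lambda$ satisfies the inequality of Definition \ref{def:stable}. The last term has order $\max(m_j,2k_j-m_j)\le p-1$, and therefore $\Lambda=ia\xi^p+\cdots$. Terms quadratic in $u$ belong to $\mathcal N$, whence $\Lambda_j\equiv iH_j+g_j^0+g_j^1\cdot u$. By \eqref{cong}, $\Lambda_j$ and $\mu_j(Ju,\xi)$ are congruent in all orders $\ge1$.

\emph{The gauge.} Let $E=E(Ju,\xi)$ and $X=E^{-1}\#L_n\#E$. Since $L_n\equiv A(Ju,\xi)$, we have $X\equiv\diag(\mu_j(Ju,\xi))$. Thus $X$ has coefficients in $\mathcal M$, $X_p=ia$, and
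\begin{equation}\label{inv}
X\equiv\Lambda\quad\text{in all orders}\ \ge1 .
\end{equation}
Suppose that $X-\Lambda$ has order $k$, with $1\le k\le p-1$. Its leading coefficient $B$ has entries in $\mathcal N$. By Lemma \ref{lem:step}(a), with $S$ in $\mathcal N$, we can make $B$ diagonal. Then $|a|^{l/p}(pa)^{-1}B$ has entries in $\mathcal N$, so it equals $\partial_x(|a|^{l/p}S)$ for a diagonal $S$ with entries in $\mathcal M$. Lemma \ref{lem:step}(b) now removes $B$. Both conjugations preserve \eqref{inv}: the first gauge is congruent to $I$, and the second is diagonal, hence commutes with $\Lambda$ modulo $\mathcal N$. After $p-1$ steps we obtain $L_n\sim\Lambda$.
\end{proof}

\subsection{Reduction on the circle}
With $a_j=a_j(Ju)$, define
$$
b_j=\frac{|a_j|^{1/p}}{2\pi}\int_\T|a_j|^{-1/p}dx,\qquad y_j(x)=\int_0^x\frac{dx'}{b_j},\qquad Z_j=b_j^{1/2}D\,b_j^{1/2}.
$$
Since $y_j$ is a diffeomorphism of $\T$, the functions $\varphi_{j,\eta}=(2\pi b_j)^{-1/2}e^{i\eta y_j}$, $\eta\in\Z$, form an orthonormal basis of $L^2(\T)$. They satisfy $Z_j\varphi_{j,\eta}=\eta\varphi_{j,\eta}$.

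\begin{proposition}\label{prop:circle}
Let $V_j\in\mathcal B$ be real, and let $W_j=V_j\partial_x+\frac12\partial_xV_j$. There are polynomials $P_j(\eta)=\sum_{k=1}^p\kappa_{j,k}\eta^k$, with $\kappa_{j,k}\in\mathcal B$ independent of $x$ and $\kappa_{j,p}\in i\R\setminus\{0\}$, such that
$$
L\sim\diag(P_j(Z_j)-W_j).
$$
The functionals $\gamma_{j,k}=\Re\kappa_{j,k}$ do not depend on the $V_j$. If all $V_j$ vanish, then $L_n\sim\diag(P_j(Z_j))$ for every $n$.
\end{proposition}

\begin{proof}
Start from $X=E_0(Ju)^{-1}\#L\#E_0(Ju)$ and the constants $\kappa_{j,p}=ia_j/b_j^p$. Suppose that
$$
X-\diag\Big(\sum_{k'>k}\kappa_{j,k'}Z_j^{k'}-W_j\Big)
$$
has order $k$, with $1\le k\le p-1$. By Lemma \ref{lem:step}(a) we may assume that its leading coefficient is $\diag(B_j)$. Define the constant $\kappa_{j,k}$ by
\begin{equation}\label{kappa}
\int_\T|a_j|^{l/p}a_j^{-1}\,(B_j-\kappa_{j,k}b_j^k)\,dx=0,\qquad l=p-1-k .
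\end{equation}
The integrand has a periodic primitive in $\mathcal B$. So Lemma \ref{lem:step}(b) replaces $B_j$ by $\kappa_{j,k}b_j^k$, which completes the step. The $V_j$ appear only at the last step $k=1$, where they add $iV_j$ to $B_j$. This does not change $\Re\kappa_{j,1}$.

Finally, $L_n-\xi^n\#L\#\xi^{-n}$ has negative order. If $Q$ is the gauge found for $V_j=0$ and $Z=\diag(Z_j)$, then $Z^n\#Q\#\xi^{-n}$ is a gauge that reduces $L_n$ to $\diag(P_j(Z_j))$.
\end{proof}

\begin{lemma}\label{lem:spec}
Let $\phi\in\mathcal U$ be smooth. The real part of the spectrum of $L[\phi]$ is bounded above (respectively, below) if and only if all the polynomials $\Re P_j[\phi]$ are bounded above (respectively, below) on $\R$.
\end{lemma}

\begin{proof}
Take $V_j=0$. By \eqref{conj} and the invertibility of $\Q$, the operator $L[\phi]$ is similar to $P+B$, where $B$ is bounded and $P=\diag(P_j(Z_j))$ is normal with compact resolvent. Let $\mathcal D$ be the union of the closed discs of radius $\|B\|+1$ centered at the eigenvalues $P_j(\eta)$, $\eta\in\Z$. For $0\le\tau\le1$, the spectrum of $P+\tau B$ lies in the interior of $\mathcal D$. This proves one implication.

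Divide the centers into $2N$ sequences, according to $j$ and the sign of $\eta$. As $\Im P_j$ has degree $p\ge2$, the distance from a center to the other centers of its sequence tends to infinity. Hence all but finitely many discs lie in components of $\mathcal D$ made of at most $2N$ discs. The Riesz projection of $P+\tau B$ attached to such a component is continuous in $\tau$, and nonzero for $\tau=0$. So the component contains an eigenvalue of $P+B$, which proves the converse.
\end{proof}

Let $\mathcal G$ be the set of $\phi\in\mathcal U$ near which each $\gamma_{j,k}$ either vanishes identically or has no zero. It is open and dense, being the complement of the boundaries of finitely many closed sets. Let $\mathcal G_-$ be the part of $\mathcal G$ where all the $\Re P_j$ are bounded above on $\R$, and let $\mathcal G_+=\mathcal G\setminus\mathcal G_-$. The degree of $\Re P_j$ and the sign of its leading coefficient are locally constant on $\mathcal G$. Hence $\mathcal G_\pm$ are open, and on $\mathcal G_-$ the upper bounds are locally uniform. By Proposition \ref{prop:circle} and the spectral theorem,
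\begin{equation}\label{Gstable}
\text{every $\phi\in\mathcal G_-$ is stable.}
\end{equation}

\section{Estimates from above}\label{sec:above}

\begin{proposition}\label{prop:wp}
If every point of an open set $\mathcal O\subset\mathcal U$ is stable, then \eqref{cp} is well-posed on $\mathcal O$.
\end{proposition}

\begin{proof}
Fix $s>s_0$ and $\phi\in\mathcal O\cap H^s$, and let $\mathcal V$ be as in Definition \ref{def:stable}.

\emph{The linear estimate.} Let $T\le1$ and $0\le\eps\le1$. Let $u,v\in C^1([0,T];H^\infty)$ be real, with
\begin{equation}\label{boot}
u(t)\in\mathcal V,\qquad\int_0^T\|\partial_tu\|_r\,dt\le1,
\end{equation}
and set $f=(\partial_t+\eps\langle D\rangle^{2p}-L_n[u])v$. Let $Q$ be the gauge for $L_n$. By \eqref{ell}, the energy $\mathcal E=\|\Q v\|^2+\|v\|_{-p}^2$ is equivalent to $\|v\|^2$. The commutator $[\Q,\langle D\rangle^{2p}]$ has order $2p-1$, so \eqref{ell} and interpolation give
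$$
\Re\langle\Q\langle D\rangle^{2p}v,\Q v\rangle\ge\|\Q v\|_p^2-C\|v\|_{p-1}\|v\|_p\ge-C\|v\|^2 .
$$
Using \eqref{conj}, stability, and the Lipschitz dependence of $\Q$ on $u$, we get $\mathcal E'\le C(1+\|\partial_tu\|_r)\mathcal E+C\|f\|\mathcal E^{1/2}$ almost everywhere. Therefore
\begin{equation}\label{lin}
\|v(t)\|\le C_n\Big(\|v(0)\|+\int_0^t\|f\|\,d\tau\Big).
\end{equation}
For $\eps=0$ this extends by density to $v\in C^1([0,T];H^p)$.

\emph{Smooth data.} Let $\mathcal V'$ be the ball concentric with $\mathcal V$ of half the radius. Let $\psi\in\mathcal V'\cap H^\infty$ with $\|\psi\|_{s_0}\le K$. For $\eps>0$, the operator $e^{-\eps t\langle D\rangle^{2p}}$ gains $p$ derivatives with norm $O((\eps t)^{-1/2})$. By the contraction principle and \eqref{moser}, the problem
$$
\partial_tu+\eps\langle D\rangle^{2p}u=F(Ju),\qquad u(0)=\psi,
$$
has an $H^\infty$ solution, which persists as long as $\|u\|_{s_0}$ is bounded. While \eqref{boot} holds, we apply \eqref{lin} to $v=\partial_x^nu$ and use Lemma \ref{lem:nl}(iii), together with $\frac d{dt}\|u\|\le C\|u\|_p$. Gronwall's inequality gives
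\begin{equation}\label{tame}
\|u(t)\|_n\le C_n\|\psi\|_n\qquad\text{for all integers }n>2p.
\end{equation}
The case $n=s_0$ yields $\|\partial_tu\|_r\le CK$. Hence \eqref{boot} persists up to a time $T>0$ depending only on $K$ and $\mathcal V$. Letting $\eps\to0$, we obtain by compactness a smooth solution $u$ of \eqref{cp} on $[0,T]$ satisfying \eqref{boot} and \eqref{tame}.

If $\tilde u\in C([0,T];H^{s_0})$ is any other solution, then $w=\tilde u-u$ solves $\partial_tw=L[u]w+\mathcal R(u,w)$. By \eqref{lin} and Lemma \ref{lem:nl}(i),
\begin{equation}\label{lip}
\|\tilde u(t)-u(t)\|\le C\|\tilde u(0)-u(0)\|,
\end{equation}
where $C$ depends on $\tilde u$ only through $\sup_t\|\tilde u\|_{2p+1}$.

\emph{Data in $H^s$.} We use the argument of Bona and Smith \cite{BS} in dyadic form, cf.\ \cite{ABITZ}. Let $S_j=\mathbf 1_{|D|\le2^j}$. For $\psi$ in a small $H^s$ neighborhood of $\phi$ and $j\ge j_0$, the previous step applies to $S_j\psi$ with fixed $K$ and $T$. Call $u_j$ the solution. Fix an integer $n>s$, and put $e_j(\psi)=2^{j(s-n)}\|S_{j+1}\psi\|_n$. Then $\sum_j e_j(\psi)^2\le C\|\psi\|_s^2$, and \eqref{lip}, \eqref{tame} give
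$$
\|u_{j+1}-u_j\|\le C2^{-js}e_j,\qquad\|u_{j+1}-u_j\|_n\le C2^{j(n-s)}e_j .
$$
The part of $u_{j+1}-u_j$ with frequencies of size $2^i$ thus has $H^s$ norm at most $Ce_j\min(2^{(i-j)s},2^{(j-i)(n-s)})$. By Young's inequality for convolutions,
$$
\sup_t\|u_{j'}-u_j\|_s^2\le C\sum_{i\ge j}e_i(\psi)^2,\qquad j'>j.
$$
The right side tends to $0$ uniformly on compact sets of data, because $|e_i(\psi)-e_i(\psi')|\le e_i(\psi-\psi')$. Each map $\psi\mapsto u_j\in C([0,T];H^s)$ is continuous, by interpolation between \eqref{tame} and \eqref{lip}. So $u_j$ converges to a solution that depends continuously on $\psi$. By \eqref{lip}, every solution in $C([0,T];H^s)$ with datum $\psi$ is the limit of the $u_j$. This gives uniqueness, and hence also smoothness for smooth data.
\end{proof}

\section{Estimates from below}\label{sec:below}

\subsection{A convexity estimate}
The next lemma is a variant of logarithmic convexity, cf.\ \cite{AN}. It says that a bounded solution with a very small datum cannot start in the strongly amplified modes.

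\begin{lemma}\label{lem:convex}
Let $\Sigma$ be a $\sigma$-finite measure space, and let $C_0T\le1/4$. Let $w\in C([0,T];L^2(\Sigma))$ satisfy, for almost every $\sigma\in\Sigma$, the equation $\partial_tw=\nu(t,\sigma)w+f$, where $\nu$ is continuous in $t$, $\|f(t)\|\le C_0\|w(t)\|$ and $\|w(T)\|\le C_0$. Assume that for each $\sigma$ the function $\omega=\Re\nu(\cdot,\sigma)$ satisfies, on all of $[0,T]$,
$$
\text{either}\quad\omega\le C_0,\qquad\text{or}\quad\omega>0\ \text{ and }\ |\partial_t\omega|\le C_0\omega .
$$
Then there is $C_1=C_1(C_0,T)$ such that, if $\|w(0)\|=e^{-B}$ with $B\ge C_1$,
$$
\|\mathbf 1_{\{\omega(0,\cdot)\ge C_1B\}}\,w(0)\|\le C_1B^{-1}\|w(0)\|.
$$
\end{lemma}

\begin{proof}
Let $\beta(t)=\beta_0e^{-C_0t}$, with $\beta_0$ chosen so that $\int_0^T\beta=B$. Then $\beta$ is comparable with $B/T$, and $\beta>C_0$ if $B$ is large. In the second alternative $\omega/\beta$ is nondecreasing. So, for each $\sigma$, the function $\omega-\beta$ can change sign only from negative to positive.

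Multiply $w$ and $f$ by $\exp(-\int_0^t\beta)$, and call the results $\tilde w$ and $\tilde f$. We integrate forward from $0$ where $\omega\le\beta$, and backward from $T$ where $\omega\ge\beta$. This gives
$$
|\tilde w(t,\sigma)|\le|\tilde w(0,\sigma)|+|\tilde w(T,\sigma)|+\int_0^T|\tilde f(\tau,\sigma)|\,d\tau .
$$
Hence $\sup\|\tilde w\|\le(1+C_0)e^{-B}+\frac14\sup\|\tilde w\|$, and so $\sup\|\tilde w\|\le Ce^{-B}$. On the set $\Sigma_+=\{\omega(0,\cdot)\ge2\beta_0\}$ we have $\omega-\beta\ge\beta$ at all times. Integrating backward once more,
$$
\|\mathbf 1_{\Sigma_+}w(0)\|\le e^{-B}\|\tilde w(T)\|+\int_0^Te^{-\int_0^t\beta}\|\tilde f\|\,dt\le CB^{-1}e^{-B}.\qedhere
$$
\end{proof}

\begin{proposition}\label{prop:illT}
Let $\X=\T$, and let $Y$ be as in Theorem \ref{thm2}. Then $\mathcal S_K(s_0)\cap Y$ has no interior point in $Y\cap\mathcal G_+$.
\end{proposition}

\begin{proof}
Let $\phi$ be such a point and $u$ a corresponding solution. It is Lipschitz in time with values in $H^r$. So on a short interval $[0,T]$ each $\Re P_j[u(t)]$ is zero or has constant degree, with leading coefficient bounded away from zero. It follows that the functions $\Re P_j[u(t)](\eta)$ satisfy the alternative of Lemma \ref{lem:convex}.

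We apply Proposition \ref{prop:circle} with $V_j=-b_j\dot y_j$, where $\dot y_j\in\mathcal B$ is the derivative of $y_j[u]$ in the direction $F(Ju)$. Along the solution we have $(\partial_t+V_j\partial_x)y_j=0$. Differentiating in $x$ gives $(\partial_t+W_j)b_j^{-1/2}=0$, and thus $\partial_t\varphi_{j,\eta}=-W_j\varphi_{j,\eta}$.

As $\phi\in\mathcal G_+$, there are an index $j_*$, a sign $\pm$ and $\delta>0$ such that $\Re P_{j_*}[\phi](\eta)\ge\delta|\eta|$ for large $\pm\eta$. Choose $\mathbf e\in\R^N$ such that the function $g=(Q_0[\phi]\mathbf e)_{j_*}$ is not identically zero. For $\lambda\in\N$ put $\eps_\lambda=e^{-\lambda/\log\lambda}$. The data $\phi+\eps_\lambda\mathbf e\cos\lambda x$ converge to $\phi$ in $Y$, so they lie in $\mathcal S_K(s_0)$ for large $\lambda$. Let $u+w$ be a corresponding solution. By Lemma \ref{lem:nl}(i), \eqref{conj}, and the invertibility and Lipschitz continuity of $\Q$,
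$$
\partial_t(\Q w)=\diag(P_j(Z_j)-W_j)\,\Q w+f,\qquad\|f\|\le C\|\Q w\|.
$$
Since $W_j$ is skew-symmetric, the numbers $w_{j,\eta}=\langle(\Q w)_j,\varphi_{j,\eta}\rangle$ satisfy
$$
\partial_tw_{j,\eta}=P_j[u(t)](\eta)\,w_{j,\eta}+\langle f_j,\varphi_{j,\eta}\rangle .
$$
After decreasing $T$, independently of $\lambda$, we can apply Lemma \ref{lem:convex} with $B=\lambda/\log\lambda+O(1)$. Put $\delta'=\frac12\min b_{j_*}[\phi]$. We conclude that the part of $(\Q w(0))_{j_*}$ with $\pm\eta\ge\delta'\lambda$ has norm $o(\eps_\lambda)$.

On the other hand, $(\Q w(0))_{j_*}=\eps_\lambda(g\cos\lambda x+O(\lambda^{-1}))$ in $L^2$. One integration by parts gives $\langle ge^{i\lambda x},\varphi_{j_*,\eta}\rangle=O((\lambda+|\eta|)^{-1})$ for $\eta<\delta'\lambda$. The same bound holds for $ge^{-i\lambda x}$ when $\eta>-\delta'\lambda$. So the part in question has norm $\eps_\lambda(\frac12\|g\|+o(1))$, a contradiction.
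\end{proof}

\begin{proposition}\label{prop:illlin}
Let $\X=\R$, and let some $g_j^0$ be unbounded above on $[0,\infty)$. Then $\mathcal S_K(2p+1)$ contains no neighborhood of $0$ in $H^\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:nl}(i), a solution bounded by $K$ in $H^{2p+1}$ satisfies $\|\partial_tu-A(0,D)u\|\le C\|u\|$. Set $w=E(0,\xi)^{-1}\hat u$ for large $|\xi|$, and $w=\hat u$ for the remaining $\xi$. Lemma \ref{lem:convex} applies on $\Sigma=\R\times\{1,\dots,N\}$, with $\nu$ equal to the eigenvalues of $A(0,\xi)$ in the first range and to $0$ in the second. Take a real datum such that, for $\xi>0$, $w(0)$ is supported in $[\lambda,\lambda+1]\times\{j\}$, and normalize it by $\|w(0)\|=e^{-\sqrt\lambda}$. These data tend to $0$ in $H^\infty$. On the support of $w(0)$ we have $\Re\nu\ge\delta\lambda$ for some $\delta>0$. By the lemma, they do not belong to $\mathcal S_K(2p+1)$ for large $\lambda$.
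\end{proof}

\subsection{Amplification on a plateau}
In the rest of this section $\X=\R$, all the $g_j^0$ are bounded above on $[0,\infty)$, and \eqref{P'} fails. Fix $j$ such that $m=m_j$ and $k=k_j$ satisfy $2k\ge m+p$. In particular $m\le p-2$. Let $d\in\R^N\setminus\{0\}$ be the leading coefficient of $g_j^1$.

We place a small wave packet on a long and low background, and test the equation against an approximate solution of the adjoint problem. Related constructions appear in \cite{Chr,JO,KO2}. Let $n\ge1$ and $q\in\N$, $q\geq2$, be parameters, and put $M=2n+2$. Constants may depend on them, and all asymptotic notation refers to $\lambda\to\infty$. Set
$$
\beta=\lambda^{m+1/2},\quad c_\lambda=\frac{\beta}{\lambda^k}\frac d{|d|^2},\quad t_\lambda=\frac{M\log\lambda}\beta,\quad V_\lambda=pa_j(0)\lambda^{p-1},\quad R=2|V_\lambda|t_\lambda .
$$
Then $R$ is comparable with $\lambda^{p-m-3/2}\log\lambda$, and
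\begin{equation}\label{sizes}
|c_\lambda|^2\le C\lambda^{m+1-p}\le C\lambda^{-1},\qquad|c_\lambda|^2R\to0 .
\end{equation}
Let $h\in C_0^\infty(-2,2)$, with $0\le h\le1$ and $h=1$ on $[-1,1]$. By \eqref{sizes}, the functions $\phi_\lambda=c_\lambda h(x/R)$ tend to $0$ in $H^\infty$.

Differentiating the equation in time gives $\partial_t^iu=F_i(u,\dots,\partial_x^{pi}u)$, with smooth functions $F_i$ vanishing at $0$. Our background is the Taylor polynomial
$$
U(t)=\sum_{i<q}\frac{t^i}{i!}F_i(\phi_\lambda,\dots,\partial_x^{pi}\phi_\lambda).
$$
It is bounded in $C^\infty([0,1];H^\infty)$ and supported in $|x|\le2R$. For $|x|\le R$ it equals a polynomial $c(t)$ with bounded coefficients. Moreover
\begin{equation}\label{U}
U=\phi_\lambda+O(t|c_\lambda|),\qquad\partial_x^iU=O(|c_\lambda|/R)\quad(i\ge1),
\end{equation}
and $f=F(JU)-\partial_tU$ is $O(t^{q-1})$ in every Sobolev norm. From \eqref{taylor}, \eqref{sizes} and \eqref{U} we get
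\begin{equation}\label{rate}
\Re\mu_j(c(t),\xi)=(1+o(1))\beta,\qquad|\xi-\lambda|\le1,\quad0\le t\le t_\lambda .
\end{equation}

\begin{lemma}\label{lem:test}
There are real functions $\psi\in C^1([0,t_\lambda];H^\infty)$, with frequencies in $\{||\xi|-\lambda|\le1\}$ and with $\|\psi(0)\|=1$, such that for large $\lambda$:
\begin{itemize}
\item[(a)] $\|\psi(t)\|\le Ce^{-(1-\eps)\beta t}$ for each fixed $\eps>0$;
\item[(b)] every $\partial_x^i\psi(t)$ is $O(\lambda^{-\infty})$ in $L^2(\{|x+V_\lambda t|\ge\lambda^{p-m-7/4}\})$;
\item[(c)] $\|(\partial_t+L[U]^*)\psi\|\le C\lambda^{-n-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A^*$ be the adjoint matrix of $A(c(t),\xi)$. Let $\nu_0=\overline{\mu_j(c(t),\xi)}$, and let $e_0$ be the corresponding eigenvector given by the $j$-th column of ${}^t\overline E{}^{-1}$. For $l\ge1$ we solve
$$
(A^*-\nu_0)e_l-\nu_le_0=-\partial_te_{l-1}+\sum_{0<i<l}\nu_ie_{l-i},
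$$
with $e_l$ in the span of the other eigenvectors. The gaps between the eigenvalues have size $\xi^p$. So $e_l$ and $\nu_l$ satisfy symbol estimates in $\xi$ of orders $-pl$ and $p-pl$, and so do their time derivatives. Finite sums $e=\sum e_l$ and $\nu=\sum\nu_l$ then satisfy $\partial_te+A^*e-\nu e=O(\xi^{-n-1})$ and $\nu-\nu_0=O(1)$. Take $0\neq\varphi\in C_0^\infty(-1,1)$ and define
$$
\widehat\Psi(t,\xi)=\varphi(\xi-\lambda)\exp\Big(-\int_0^t\nu(\tau,\xi)\,d\tau\Big)e(t,\xi),\qquad\psi=\frac{\Re\Psi}{\|\Re\Psi(0)\|}.
$$
The denominator is comparable with $1$, and (a) follows from \eqref{rate}.

By \eqref{sizes} we have $\partial_\xi\nu=-iV_\lambda+O(\lambda^{p-3/2})$, and the higher $\xi$-derivatives of $\nu$ are $O(\lambda^{p-2})$. So each $\xi$-derivative of $e^{-iV_\lambda t\xi}\widehat\Psi$ costs at most a factor $C\lambda^{p-3/2}t_\lambda=CM\lambda^{p-m-2}\log\lambda$. Plancherel's theorem gives (b).

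Finally, $(\partial_t+A(c(t),D)^*)\Psi=O(\lambda^{-n-1})$ in $L^2$. The real differential operator $L[U]^*-A(c(t),D)^*$ has bounded coefficients supported in $|x|\ge R$. There $|x+V_\lambda t|\ge R/2$, so (c) follows from (b).
\end{proof}

Suppose that the datum
\begin{equation}\label{datum}
\phi_\lambda+\lambda^{-n}\psi(0),
\end{equation}
which belongs to $H^\infty$ and tends to $0$ in $H^{n-1}$, lies in $\mathcal S_K(s)$ for some $s\ge2p+1$. Let $U+w$ be a corresponding solution, so that
\begin{equation}\label{weq}
\partial_tw=L[U]w+\mathcal R(U,w)+f,\qquad w(0)=\lambda^{-n}\psi(0).
\end{equation}
We integrate $\frac d{dt}\langle w,\psi\rangle$ over $[0,t_\lambda]$. Lemma \ref{lem:test}(a), with $\eps=1/2$, gives $\|\psi(t_\lambda)\|\le C\lambda^{-n-1}$. Also $\langle f,\psi\rangle=O(\lambda^{-\infty})$, by the frequency support of $\psi$. Using Lemma \ref{lem:test}(c), we arrive at
\begin{equation}\label{key}
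\lambda^{-n}\le\int_0^{t_\lambda}|\langle\mathcal R(U,w),\psi\rangle|\,dt+C\lambda^{-n-1}.
\end{equation}
It remains to show that the nonlinear term is too small for this to hold.

\begin{proposition}\label{prop:loss}
Let $\ell\ge0$, and let $s$ be sufficiently large in terms of $p$ and $\ell$. Then $\mathcal S_K(s)$ contains no neighborhood of $0$ in $H^{s+\ell}$.
\end{proposition}

\begin{proof}
Fix $q>2(\ell+p+2)$, let $s\ge pq+p+2$, and take $n=s+\ell+1$. If the claim fails, the datum \eqref{datum} lies in $\mathcal S_K(s)$ for large $\lambda$. The solution $u=U+w$ has $\partial_t^qu=F_q(u,\dots,\partial_x^{pq}u)$ bounded in $H^{p+1}$. Taylor's formula in time therefore gives, for $t\le t_\lambda$,
$$
\|w(t)\|_{p+1}\le C\|w(0)\|_{pq+1}+Ct_\lambda^q\le C\lambda^{-\ell-p-2}.
$$
By Lemma \ref{lem:nl}(ii),
$$
|\langle\mathcal R,\psi\rangle|\le\|\mathcal R\|_{s-p}\|\psi\|_{p-s}\le C\lambda^{-\ell-p-2}\lambda^{p-s}=C\lambda^{-n-1}.
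$$
This contradicts \eqref{key}.
\end{proof}

\subsection{A weighted estimate for scalar equations}
When $N=1$, all high frequencies travel in the same direction. An exponential weight, as in Kato's work \cite{Kato} on the KdV equation, then gives an upper bound for $w$ that matches the decay of $\psi$. This removes the restriction on the loss of derivatives.

\begin{proposition}\label{prop:scalar}
If $N=1$, then $\mathcal S_K(2p+1)$ contains no neighborhood of $0$ in $H^\infty$.
\end{proposition}

\begin{proof}
If the claim fails, there is $n$ such that $\mathcal S_K(2p+1)$ contains all smooth data that are small in $H^{n-1}$. Thus \eqref{weq} and \eqref{key} hold for large $\lambda$, whatever the choice of $q$.

By (H), $p=2p_*+1$ is odd and $a:=a_1=(-1)^{p_*}A_p$. Changing $x$ into $-x$ if necessary, we assume $a>0$. We have $g_1^1=\sum_i d_i\xi^{2i}$, where $d_i=(-1)^i\partial_{z_0}A_{2i}(0)$. So $k$ is even, $d_{k/2}=d$, and $d_i=0$ for $2i>k$.

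Let $\zeta$ be smooth, with $0<\zeta\le1$, $\zeta=1$ on $[-2,2]$, and $\zeta=e^{-|x|}$ for large $|x|$. Then $|\zeta^{(i)}|\le C_i\zeta$. Put $\zeta_R=\zeta(\cdot/R)$ and
$$
\vartheta=\frac k{p-1},\qquad\eps=\frac1{12M},\qquad\alpha=\frac{(\vartheta+\eps)\beta}{V_\lambda},\qquad\Theta(x)=\alpha\int_0^x\zeta_R^2\,dx' .
$$
The number $\alpha$ is comparable with $\lambda^{m+3/2-p}$, and $\alpha R=2(\vartheta+\eps)M\log\lambda$. Hence $0<\Theta'\le1$ and $e^{|\Theta|}\le\lambda^{C_*}$, with $C_*$ independent of $q$. We fix $q$ so that $\lambda^{C_*}t_\lambda^{q-1}\le\lambda^{-n}$ for large $\lambda$.

We claim that, for large $\lambda$, $t\le t_\lambda$ and real $v\in H^p$,
\begin{equation}\label{garding}
\langle e^\Theta L[U]e^{-\Theta}v,v\rangle\le(1-\vartheta+\eps)\beta\|v\|^2 .
\end{equation}
Write $e^\Theta L[U]e^{-\Theta}=\sum_iA_i(JU)(\partial_x-\Theta')^i=A(0,D)+\sum_if_i\partial_x^i$. On the support of $U$ we have $\Theta'=\alpha$, and $|c_\lambda|^2+|c_\lambda|/R=o(\alpha)$ by \eqref{sizes}. Also, all derivatives of $\Theta'$ are $O(\Theta'/R)$. By \eqref{U}, all $x$-derivatives of the $f_i$ are therefore $o(\Theta')$, and
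\begin{align*}
f_{p-1}&=\partial_{z_0}A_{p-1}(0)U-(pA_p(0)+o(1))\Theta',\\
f_i&=\partial_{z_0}A_i(0)U+O(\Theta'),\qquad i<p-1.
\end{align*}
For real $f$ and $v$, integration by parts gives
$$
\int f\,v\,\partial_x^lv\,dx=\sum_{2i\le l}c_{l,i}\int\partial_x^{l-2i}f\,|\partial_x^iv|^2dx,\qquad c_{2i,i}=(-1)^i.
$$
Since $\langle A(0,D)v,v\rangle\le C\|v\|^2$, the left side of \eqref{garding} is at most $C\|v\|^2+\sum_{i\le p_*}\int B_i|\partial_x^iv|^2dx$, where
$$
B_{p_*}=d_{p_*}U-(pa(0)+o(1))\Theta',\qquad B_i=d_iU+O(\Theta')\quad(i<p_*).
$$
We have $dU\le(1+o(1))\beta\lambda^{-k}\zeta_R^2$, $|U|\le C\beta\lambda^{-k}\zeta_R^2$ and $pa(0)\Theta'=(\vartheta+\eps)\beta\lambda^{1-p}\zeta_R^2$. Setting $I_i=\lambda^{-2i}\|\zeta_R\partial_x^iv\|^2$, we obtain the upper bound
$$
C\|v\|^2+\beta\Big(I_{k/2}-(\vartheta+\eps)I_{p_*}+o(1)\sum_{i\le p_*}I_i\Big).
$$
Since $|\partial_x^i\zeta_R|\le C\zeta_R$, the same bound holds with $\tilde I_i=\lambda^{-2i}\|\partial_x^i(\zeta_Rv)\|^2$ in place of $I_i$. By Plancherel's theorem and Young's inequality,
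$$
\tilde I_i\le\frac i{p_*}\tilde I_{p_*}+\Big(1-\frac i{p_*}\Big)\tilde I_0 .
$$
As $k/(2p_*)=\vartheta$, $\tilde I_0\le\|v\|^2$ and $\beta\to\infty$, this proves \eqref{garding}.

We have $\alpha\lambda^{p-m-7/4}\to0$ and $|\Theta(x)|\le\alpha|x|$. So Lemma \ref{lem:test}(a),(b) give $\|e^\Theta\psi(0)\|\le C$ and
$$
\|e^{-\Theta}\psi(t)\|\le Ce^{\alpha V_\lambda t}e^{-(1-\eps)\beta t}=Ce^{(\vartheta-1+2\eps)\beta t}.
$$
On the other hand, \eqref{weq}, \eqref{garding}, Lemma \ref{lem:nl}(i) and the choice of $q$ give, by Gronwall's inequality,
$$
\|e^\Theta w(t)\|\le C\lambda^{-n}e^{(1-\vartheta+\eps)\beta t}.
$$
Using Lemma \ref{lem:nl}(i) again,
$$
\int_0^{t_\lambda}|\langle\mathcal R,\psi\rangle|\,dt\le Ct_\lambda\lambda^{-n}e^{3\eps\beta t_\lambda}=Ct_\lambda\lambda^{1/4-n}=o(\lambda^{-n}).
$$
This contradicts \eqref{key}.
\end{proof}

\section{The proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proofs}

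\begin{proof}[Proof of Theorem \ref{thm1}]
We first check that \eqref{P} and \eqref{P'} are equivalent. Since $A(c,-\xi)=\overline{A(c,\xi)}$, only large positive $\xi$ matter. If \eqref{P'} holds, there is $\delta>0$ such that $g_j^0\le C-\delta\xi^{m_j}$, and
$$
|g_j^1(\xi)\cdot c|\le C|c|\,\xi^{(m_j+p-1)/2}\le\delta\xi^{m_j}+C|c|^2\xi^{p-1}.
$$
So \eqref{taylor} gives \eqref{P}. If some $g_j^0$ is unbounded above, \eqref{P} fails for $c=0$, and conversely. In the remaining case \eqref{P} fails along $(c_\lambda,\lambda)$, by \eqref{sizes} and \eqref{rate}.

If \eqref{P} holds, well-posedness on $\mathcal U$ follows from Propositions \ref{prop:line} and \ref{prop:wp}. If \eqref{P} fails for $c=0$, then (i) and (ii) follow from Proposition \ref{prop:illlin} and Lemma \ref{lem:baire}. In the remaining case they follow from Propositions \ref{prop:loss} and \ref{prop:scalar} and the same lemma. Finally, (i) with $\ell=0$ excludes well-posedness on any nonempty open set.
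\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Statement (i) is Lemma \ref{lem:spec}. Statement (ii) follows from \eqref{Gstable} and Proposition \ref{prop:wp}, and (iii) from Proposition \ref{prop:illT} and Lemma \ref{lem:baire}.

By Lemma \ref{lem:spec} and continuity, (c) holds if and only if all the $\gamma_{j,k}$ vanish on $\mathcal O$. In that case $\mathcal O\subset\mathcal G_-$. Reversing time replaces $F$ by $-F$ and preserves (H) and (c), so (c) implies (a). Clearly (a) implies (b). If (b) holds, then by (iii) and the density of $Y$, the set $\mathcal O$ meets neither $\mathcal G_+(F)$ nor $\mathcal G_+(-F)$. Thus the open set $\mathcal O\cap\mathcal G_-(F)\cap\mathcal G_-(-F)$ is dense in $\mathcal O$. At its smooth points the spectrum lies in a vertical strip, so the $\gamma_{j,k}$ vanish there. By continuity they vanish on $\mathcal O$, which is (c).

Now let $N=1$, fix a smooth $\phi$, and drop the index $j$. All the $\gamma_k$ vanish exactly when all the ratios $\kappa_k/\kappa_p$ are real. In \eqref{kappa} with $k=p-1$ we have $B=i^{p-1}A_{p-1}-\frac p2\partial_xa$ and $a=i^{p-1}A_p$. Hence $\kappa_{p-1}$ is a nonzero real multiple of $\int A_{p-1}/A_p\,dx$, and the first identity in (d) means $\gamma_{p-1}=0$.

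The functional $\Tr X=(2\pi)^{-1}\int_\T X_{-1}\,dx$ vanishes on commutators of scalar symbols \cite{Adl}, so it is invariant under gauges. For $1\le l\le p-2$ put $\tau_l=\Tr\,(L/\kappa_p)^{l/p}$, using the $p$-th root with leading term $b\xi$. A term of order $0$ added to $L$ changes this power only in orders $\le l-p\le-2$. So we may replace $L$ by $P(Z)$. Moreover $\Tr Z^{-1}=1$, and $\Tr Z^k=0$ for $k\ne-1$. Therefore $\tau_l$ is the coefficient of $\eta^{-1}$ in $(P(\eta)/\kappa_p)^{l/p}$, that is,
$$
\tau_l=\frac lp\,\frac{\kappa_{p-1-l}}{\kappa_p}+\Big(\text{a real polynomial in }\frac{\kappa_{p-l}}{\kappa_p},\dots,\frac{\kappa_{p-1}}{\kappa_p}\Big).
$$
By induction on $l$, all the $\gamma_k$ vanish if and only if $\gamma_{p-1}=0$ and $\tau_1,\dots,\tau_{p-2}$ are real. Finally, $(L/\kappa_p)^{1/p}$ is a real constant multiple of $-iL^{1/p}$, and $\partial_x^{-1}$ has symbol $-i\xi^{-1}$. So $\tau_l$ is a nonzero real multiple of $(-i)^{l+1}\int\res L^{l/p}dx$. It is always real for odd $l$, and for even $l$ it is real exactly when the integral vanishes. This proves that (c) and (d) are equivalent.
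\end{proof}

\end{document}
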